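\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Borel selectors on perfect trees omit only countably many reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PT}{\mathcal{T}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\nx}{\operatorname{next}}
\begin{document}
\maketitle

\begin{abstract}
A selector is a function which picks one path from each perfect binary tree. We first show that every Borel selector takes all but countably many reals as values. More generally, if a Borel relation holds between each perfect tree and at least one of its paths, then all but countably many reals bear that relation to some tree. The countability theorems of Anderson for genericity and of Reimann and Slaman for randomness are special cases. Second, we prove that the statement about selectors is equivalent to Borel determinacy over second order arithmetic with countable choice. In particular, it cannot be proved in Zermelo set theory with choice. Finally, we extend the theorem from reals to the classes of an arbitrary Borel equivalence relation.
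\end{abstract}

\section{Introduction}

A real $X\in 2^\omega$ is $n$-generic relative to a perfect tree $T$ if it lies on $T$ and meets or avoids, within $T$, every $\Sigma^0_n(T)$ set of strings. Anderson \cite{And} proved that for each $n$ only countably many reals lack such a tree. Reimann and Slaman \cite{RS} proved the corresponding theorem for $n$-randomness with respect to continuous measures. The two proofs have the same shape. Borel determinacy supplies a cone of suitable Turing degrees, and Kumabe--Slaman forcing moves a given real into a relativized cone. A lemma special to genericity or randomness then transfers the property across a Turing equivalence. In both cases the authors show that no fixed finite number of iterates of the power set suffices for all $n$.

One would like to know which features of genericity and randomness are responsible for these theorems. We show that only two matter: the notion is Borel, and each perfect tree has at least one path satisfying it. Let $\PT$ be the Polish space of perfect subtrees of $2^{<\omega}$, and let $[T]$ be the set of paths through $T$.

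\medskip\noindent\textbf{Definition:} A \emph{selector} is a function $f:\PT\to 2^\omega$ such that $f(T)\in[T]$ for all $T$.

\medskip\noindent\textbf{Definition:} A \emph{selection relation} is a set $\B\subseteq\PT\times 2^\omega$ such that every section $\B^T=\{X\mid (T,X)\in\B\}$ is a nonempty subset of $[T]$.

\medskip
Our first result, Theorem \ref{main}, is that the sections of a Borel selection relation cover all but countably many reals. Thus \emph{every Borel selector has co-countable range}. No invariance is assumed, and the sections need not be large in any sense. It is obvious that the reals omitted by a Borel selector form a coanalytic set with no perfect subset. But such a set can be uncountable, as happens in $L$, and our theorem is proved in ZFC.

Our second result, Theorem \ref{equiv}, gives the exact strength of this statement. Over second order arithmetic with countable choice it is equivalent to Borel determinacy. So an assertion which mentions only perfect sets, Borel functions and countability needs uncountably many iterates of the power set, in the sense of Friedman \cite{Fr71}. The same holds for the transfinite form of Anderson's theorem. The lower bounds in \cite{And,RS} concern finite levels and rest on an analysis of master codes in $L$. Our argument covers all countable levels and uses no fine structure.

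Our third result, Theorem \ref{silver}, replaces equality by a Borel equivalence relation $E$. A Borel function which picks a point from each perfect set of pairwise inequivalent reals takes as a value every member of all but countably many $E$-classes. The game used for the first theorem does not produce such sets, so a different argument is needed.

Borel selectors have been studied with regard to injectivity \cite{BPP} and to the number of pairwise disjoint selectors \cite{BD}. We know of no earlier theorem that their ranges are co-countable. Friedman \cite{Fr81} found other statements about Borel functions which need uncountably many iterates of the power set. Among earlier ideas, we use Davis's perfect set game \cite{Davis}, Friedman's comparison of possibly ill-founded hierarchies \cite{Fr71}, which also underlies \cite{And,RS}, and the theorems of Mycielski \cite{Myc} and Silver \cite{Silver}.

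We write $h_T$ for the order preserving homeomorphism from $2^\omega$ onto $[T]$, and $\mu_T$ for the image of Lebesgue measure under $h_T$. The following facts are standard. In them $W$ is a standard Borel space, $Y$ is $2^\omega$ or its square, and $\mathcal A\subseteq W\times Y$ is Borel. By means of $h_T$ they also apply to $[T]$, uniformly in $T$.

\begin{itemize}
\item[(F1)] A Borel subset of $2^\omega\times2^\omega$ is meager iff comeager many of its sections are meager (Kuratowski--Ulam \cite[8.41]{Kec}).
\item[(F2)] For open $U$, the set of $w$ such that $\mathcal A^w$ is meager in $U$ is Borel. The function $(w,\mu)\mapsto\mu(\mathcal A^w)$, for probability measures $\mu$, is Borel \cite[16.1, 17.25]{Kec}.
\item[(F3)] There are open sets $U^w$ and dense open sets $D^w_k$, with codes depending on $w$ in a Borel way, such that $\mathcal A^w$ agrees with $U^w$ on $\bigcap_k D^w_k$. This follows from the usual induction showing that Borel sets have the Baire property.
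\end{itemize}

\section{Co-Countably Many Reals Are Selected}

In the perfect set game, player I repeatedly offers two strings and player II chooses one. We ask II to build a perfect tree at the same time. A strategy for I determines a perfect tree of possible outcomes, which depends on the tree that II builds. Since II moves second, she can make the two trees equal. This will defeat every strategy for I.

\begin{theorem}\label{main}
Let $\B$ be a Borel selection relation. There is a real $\tau$ such that every real not recursive in $\tau$ belongs to $\B^T$ for some perfect tree $T$.
\end{theorem}

\begin{proof}
A \emph{scheme} is a family $z=(z_t\mid t\in2^{<\omega})$ of binary strings such that $z_{\langle\rangle}=\langle\rangle$ and $z_{t0},z_{t1}$ are incompatible extensions of $z_t$. Its $k$th level is the finite family $(z_t\mid t\in 2^k)$. The initial segments of the strings $z_t$ form a perfect tree $T_z$, which depends continuously on $z$.

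Consider the following game. Round $k$ begins with a current string $s_k$, where $s_0=\langle\rangle$. Player I offers two incompatible extensions $s^0_k,s^1_k$ of $s_k$. Player II plays a bit $i_k$ together with level $k+1$ of a scheme $z$, continuing the levels she has already played. We set $s_{k+1}=s_k^{i_k}$. At the end let $X=\bigcup_k s_k$. Player II wins iff $X\in\B^{T_z}$. This is a Borel game with countably many possible moves, so it is determined \cite{Martin}.

\begin{claim}
Player I has no winning strategy.
\end{claim}

\begin{proof}
Let $\sigma$ be a strategy for I. We define a scheme $z$ by levels. Suppose the levels up to $k$ are defined. For $t\in2^k$, let $p_t$ be the position after $k$ rounds in which I has followed $\sigma$ and II has played the bits of $t$ and levels $1,\dots,k$ of $z$. We maintain inductively that the current string at $p_t$ is $z_t$. Let $z_{t0},z_{t1}$ be the pair which $\sigma$ offers at $p_t$. Doing this for every $t\in 2^k$ defines level $k+1$ and preserves the induction hypothesis.

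Now choose $X\in\B^{T_z}$. Since $X\in[T_z]$, there is a real $C$ with $X=\bigcup_k z_{C|k}$. If II plays the bits of $C$ and the scheme $z$ against $\sigma$, the outcome is $X$ and II wins.
\end{proof}

Hence II has a winning strategy $\tau$. Let $p$ be a position consistent with $\tau$ at the start of a round, with current string $s$. Say that $X$ is \emph{stuck} at $p$ if $s\subset X$ and, whatever pair I offers at $p$, the string chosen by $\tau$ is not an initial segment of $X$.

If $X$ is stuck at $p$ then $X$ is recursive in $\tau$. Indeed, given $s'$ with $s\subseteq s'\subset X$, let I offer $s'0,s'1$ at $p$. The string which $\tau$ does not choose is an initial segment of $X$.

So if $X$ is not recursive in $\tau$, it is never stuck. Then I can play against $\tau$ so that every current string is an initial segment of $X$. The outcome of this play is $X$ and II wins it, so $X\in\B^{T_z}$ for the scheme $z$ that she builds.
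\end{proof}

The hypothesis cannot be weakened from Borel to analytic in ZFC. If $V=L$ there is an uncountable coanalytic set $A$ with no perfect subset, and we may take $\B^T=[T]\setminus A$.

\begin{corr}\label{sel}
Every Borel selector has co-countable range. An arbitrary set of reals is countable iff it is disjoint from the range of some Borel selector.
\end{corr}

\begin{proof}
The graph of a Borel selector is a Borel selection relation. Conversely, given a list of reals, we can diagonalize against it along any perfect tree in a Borel way.
\end{proof}

The same holds for a Borel function $f$ which picks a point from each nonempty compact perfect subset of $\mathbb R$. For an integer $m$, let $e_m:2^\omega\to[m,m+1]$ be given by binary expansion. This map is at most two-to-one, so it takes perfect sets to perfect sets. Apply the theorem to $\B^T=\{X\in[T]\mid e_m(X)=f(e_m([T]))\}$.

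\medskip\noindent\textbf{Definition:} Let $\alpha\geq1$ be a countable ordinal with a fixed presentation recursive in $Z$. A path $X$ through $T$ is \emph{$\alpha$-generic$(Z)$ relative to $T$} if for each $\Sigma^0_\alpha(T\oplus Z)$ set $S\subseteq T$, some initial segment of $X$ is in $S$ or has no extension in $S$.

\medskip
This is a Borel selection relation. So is the relation ``$X$ is $n$-random for $\mu_T$ relative to $T$''. Theorem \ref{main} therefore contains the countability theorems of \cite{And,RS}, and proves them without forcing.

It also gives a join theorem for every Borel operator $g:\PT\to2^\omega$. All but countably many reals have the form $h_T(g(T))$, and so are truth table equivalent to $g(T)$ relative to $T$. For jump operators, related theorems with explicit exceptional sets are due to Posner and Robinson \cite{PR}, Shore and Slaman \cite{SS}, and Woodin \cite{Woodin}.

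Our last application concerns two classical notions of smallness. A set is perfectly meager if it is meager in every perfect set. It is universally null if it is null for every continuous probability measure. There are uncountable sets of both kinds in ZFC (see \cite{Miller}). We ask that the smallness be witnessed in a Borel way.

\medskip\noindent\textbf{Definition:} A set $A$ is \emph{uniformly perfectly meager} if there is a Borel set $\N$ such that, for each $T\in\PT$, the section $\N^T$ is a meager subset of $[T]$ containing $A\cap[T]$. It is \emph{uniformly universally null} if there is a Borel set $\N$ such that $A\subseteq\N^\mu$ and $\mu(\N^\mu)=0$ for each continuous probability measure $\mu$.

\begin{corr}\label{small}
Every uniformly perfectly meager set and every uniformly universally null set is countable.
\end{corr}

\begin{proof}
Apply Theorem \ref{main} to $\B^T=[T]\setminus\N^T$ or to $\B^T=[T]\setminus\N^{\mu_T}$.
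\end{proof}

\section{Borel Determinacy Required}

We now show that the use of determinacy above cannot be avoided. Our base theory is $\mathrm Z_2+\mathrm{AC}$, second order arithmetic with the scheme of countable choice. It is contained in ZC, Zermelo set theory with choice. It is also contained in ZFC$^-$, set theory without the power set axiom, formulated with collection and the well-ordering principle.

\begin{theorem}\label{equiv}
The following are equivalent over $\mathrm Z_2+\mathrm{AC}$.
\begin{enumerate}
\item Every Borel game on $\omega$ is determined.
\item The sections of any Borel selection relation cover all but countably many reals.
\item Every Borel selector has co-countable range.
\item For all $\alpha$ and $Z$, all but countably many reals are $\alpha$-generic$(Z)$ relative to some perfect tree.
\item Every uniformly perfectly meager set is countable.
\item Every uniformly universally null set is countable.
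\end{enumerate}
\end{theorem}

In (5) and (6) it is enough to consider the largest set with a given witness $\N$. This set is coanalytic, so all six are statements of second order arithmetic.

The main task is to derive (1) from (5) and from (6). We will see that an undetermined game prevents a certain hierarchy of definable sets from closing off. The theories of its levels then give uncountably many reals. Possibly ill-founded versions of the hierarchy can be compared in a Borel way, and a well-founded version never loses a comparison. By (F1), only meager many paths of a tree can be unbeaten by almost all the others.

Coding sets by well-founded trees, $\mathrm Z_2+\mathrm{AC}$ interprets ZFC$^-+{}$``every set is countable'' without changing the reals \cite[VII.3]{Simpson}. We work in this set theory until Theorem \ref{equiv} is proved.

We need a local form of Martin's theorem: ZFC$^-$ proves that if $\alpha$ is countable and $V_{\omega+\alpha}$ exists, then all $\mathbf\Sigma^0_\alpha$ games on $\omega$ are determined (see \cite[\S2.3]{MarBook} and \cite{Hach} for sharper bounds). Here the existence of $V_{\omega+\alpha}$ includes that of the sequence of earlier levels. The same implication is provable in ZC. This is because the well-founded extensional relations on subsets of $V_{\omega+\alpha}$ interpret ZFC$^-+{}$``$V_{\omega+\alpha}$ exists'', again with the same reals.

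Fix a Borel game. Choose an infinite countable ordinal $\alpha$ and a set $a\subseteq\omega$ which codes both a well-ordering of type $\alpha$ and a $\mathbf\Sigma^0_\alpha$ definition of the payoff. Let
$$\rho=\omega+\alpha+\omega\qquad\mbox{and}\qquad A_0=V_\omega\cup\rho\cup\{a\}.$$

\noindent\textbf{Definition:} A \emph{frame} is a countable transitive set $A\supseteq A_0$ whose members have rank less than $\rho$, together with a linear order $\prec$ of $A$. We view it as the structure $(A,\in,\prec,\rk)$, where $\rk$ is the rank function. A subset of $A$ is \emph{new} if it is definable over this structure with parameters, has rank less than $\rho$, and is not a member of $A$.

\begin{lemma}\label{closed}
If some well-ordered frame has no new subsets, then the game is determined.
\end{lemma}

\begin{proof}
Let $A$ be such a frame. Since $\rho$ is a limit ordinal, the sets required by pairing, union, power set and separation in $A$ have rank less than $\rho$. They are definable, so they belong to $A$. For the same reason $A$ contains the restriction of $\prec$ to any of its members, and the sequence $\langle V_\eta\cap A\mid\eta\leq\omega+\alpha\rangle$. Thus $A$ satisfies ZC and ``$V_{\omega+\alpha}$ exists''. As $a\in A$, the ordinal $\alpha$ is countable in $A$, and $A$ satisfies that the game is determined.

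That a given strategy is winning is a $\Pi^1_1$ statement about the strategy and $a$. So it suffices to show that any linear order $L$ of $\omega$ which is a well-ordering in $A$ is really a well-ordering. In $A$, the restriction of $\prec$ to the reals is an uncountable well-ordering. By comparability of well-orderings in $A$, the order $L$ is isomorphic to an initial segment of it. Since $\prec$ is really a well-ordering, so is $L$.
\end{proof}

Fix a list $\varphi_0,\varphi_1,\dots$ of the formulas of the language of frames. Given a frame $A$, take the first $\varphi_m$ which defines a new set from some parameters. Take the lexicographically least tuple of parameters for which it does so, and let $\nx(A)$ be the resulting set. If there is no such formula or no least tuple, $\nx(A)$ is undefined.

\begin{lemma}\label{compare}
Suppose the game is not determined. Then there are a Borel set $\C$ of reals and Borel relations $\sqsubseteq$ and $\lhd$ on $\C$ such that:
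\begin{itemize}
\item[(a)] for each $y\in\C$ there are only countably many $y'\sqsubseteq y$;
\item[(b)] if $y\lhd y'$ and $y'\lhd y$, then $y\sqsubseteq y'$ or $y'\sqsubseteq y$;
\item[(c)] $\W=\{y\in\C\mid y\lhd y'\mbox{ for all }y'\in\C\}$ is uncountable.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{closed}, $\nx(A)$ is defined for every well-ordered frame $A$. Well-order $A_0$ in any way and define frames $A_\delta$ for all ordinals $\delta$. At successors, let $s_\delta=\nx(A_\delta)$ and add $s_\delta$ as the last element to form $A_{\delta+1}$. At limits, take unions.

The sets $s_\delta$ are distinct and have rank less than $\rho$. By replacement, there is a least $\xi<\rho$ which is the rank of $s_\delta$ for unboundedly many $\delta$. By replacement again, there is a $\delta_0$ such that $\rk(s_\delta)\geq\xi$ for all $\delta\geq\delta_0$. Let $A^*=A_{\delta_0}$, and let $\Delta$ be the unbounded class of $\delta\geq\delta_0$ with $\rk(s_\delta)=\xi$. Then
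$$s_\delta\subseteq A^*\quad\mbox{for every }\delta\in\Delta.$$

Add to the language a constant for each member of $A^*$. Call a frame $M$ a \emph{tower} if it has the frame $A^*$ as an initial segment, it has a last element, and for each $s\in M\setminus A^*$ the predecessors of $s$ form a frame $M_{\prec s}$ with $\nx(M_{\prec s})=s$. Each constant is interpreted by the set it names. For $\delta\in\Delta$, the frame $A_{\delta+1}$ is a tower.

\begin{claim}
There is a countable set $\Theta$ of sentences of the form $\forall v\bigvee_i\theta_i(v)$, with each $\theta_i$ first order, whose countable models are exactly the structures isomorphic to towers.
\end{claim}

\begin{proof}
First order sentences are a special case of this form. We require extensionality and the atomic diagram of $A^*$. We require that every member or $\prec$-predecessor of a constant is a constant, and that every value of $\rk$ is the constant for an ordinal below $\rho$. We add the first order statement that $\rk(v)=\sup\{\rk(u)+1\mid u\in v\}$ for all $v$. These conditions make $\in$ well-founded, and in the transitive collapse the constants and $\rk$ have their intended meanings. We also require that $\prec$ is a linear order with a last element.

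It is first order to say that a given formula defines a new set over the predecessors of $v$ from given parameters. Indeed, a set has rank less than $\rho$ just when some value of $\rk$ bounds the ranks of its members. So there is a first order formula $\psi_m(v)$ saying that, over the predecessors of $v$, the first formula to define a new set is $\varphi_m$, there is a least tuple for which it does so, and $v$ is the set defined. Our last sentence is
$$\forall v\Bigl(\bigvee_{c\in A^*}v=c\ \vee\ \bigvee_m\psi_m(v)\Bigr).$$
It implies that each $v\notin A^*$ comes after all of its members, so that the predecessors of such a $v$ form a frame.
\end{proof}

Let $\C$ be the set of first order theories, viewed as reals, of towers in which every element is definable without parameters. Two such towers with the same theory are isomorphic, hence equal, since they are transitive. Write $M_y$ for the one with theory $y$.

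For a complete theory $y$, let $D_y$ be the structure made of the formulas which, according to $y$, define a single element. Equality and the other symbols are interpreted as $y$ dictates. Then $y\in\C$ iff $D_y$ satisfies $y$ and $\Theta$, and in that case $D_y\cong M_y$. So $\C$ is Borel. The relation ``the $i$th element of $D_y$ and the $j$th element of $D_{y'}$ collapse to the same set'' is also Borel. This follows by induction on the rank, which is below the fixed countable ordinal $\rho$, since two sets are equal iff each member of either equals a member of the other.

For $y,y'\in\C$, let $J$ be the set of $s\in M_y\cap M_{y'}$ which have the same predecessors, in the same order, in both towers. It is a common initial segment of the two towers and contains $A^*$. Define
\begin{eqnarray*}
y\sqsubseteq y' &\iff& M_y=J,\\
y\lhd y' &\iff& M_y\setminus J\mbox{ is empty or has a least element.}
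\end{eqnarray*}
Both relations are Borel by the previous paragraph.

A tower which is an initial segment of $M_y$ is determined by its last element. This gives (a).

For (b), suppose that $M_y\setminus J$ and $M_{y'}\setminus J$ have least elements $s$ and $s'$. Then $s=\nx(J)=s'$, so $s\in J$, a contradiction. Hence if $y\lhd y'$ and $y'\lhd y$, one of the two differences is empty.

For (c), let $\delta\in\Delta$ and let $y_\delta$ be the theory of $A_{\delta+1}$. Since $A_{\delta+1}$ is well-ordered by $\prec$, its definable elements form an elementary substructure. By the form of $\Theta$, this substructure satisfies $\Theta$. Hence $y_\delta\in\C$ and $M_{y_\delta}$ is well-ordered, so $y_\delta\in\W$. The theory $y_\delta$ says which constants belong to the last element. Since $s_\delta\subseteq A^*$, it determines $s_\delta$, and therefore $\delta$. If $\W$ were countable, replacement would give a bound on $\Delta$. So $\W$ is uncountable.
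\end{proof}

\begin{lemma}\label{fubini}
The set $\W$ of Lemma \ref{compare} is uniformly perfectly meager and uniformly universally null.
\end{lemma}

\begin{proof}
For $y\in\C$ let $L_y=\{y'\in\C\mid\neg(y\lhd y')\}$, and put
$$\N^T=\{y\in\C\cap[T]\mid L_y\cap[T]\mbox{ is meager in }[T]\}.$$
By (F2), $\N$ is Borel. If $y\in\W$ then $L_y$ is empty, so $\W\cap[T]\subseteq\N^T$.

Let $Q$ be the set of pairs $(y,y')\in\N^T\times\N^T$ such that $y'\in L_y$ or $y'\sqsubseteq y$. By (a), every section $Q^y$ is meager in $[T]$, so $Q$ is meager in $[T]\times[T]$ by (F1). By (b), $\N^T\times\N^T$ is the union of $Q$ and its mirror image. Hence $\N^T\times\N^T$ is meager, and by (F1) again $\N^T$ is meager in $[T]$.

For a continuous measure $\mu$, let $\N^\mu=\{y\in\C\mid\mu(L_y)=0\}$. The same argument, with Fubini's theorem in place of (F1), shows that $\mu(\N^\mu)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
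The arguments of Section 2 show that (1) implies (2), and that (2) implies (3) and (6).

Assume (3) and fix $\alpha$ and $Z$. Given $T$, go through the $\Sigma^0_\alpha(T\oplus Z)$ subsets of $T$ in order. At each step pass to the first extension of the current node which lies in the set, if there is one, and then extend by one more bit in $T$. This defines a Borel selector whose value at $T$ is $\alpha$-generic$(Z)$ relative to $T$. So (4) holds.

Assume (4), and let $\N$ witness that $A$ is uniformly perfectly meager. By (F3) there are dense open subsets $D^T_k$ of $[T]$, Borel in $T$, whose intersection misses $\N^T$. For some fixed $\alpha$ and $Z$, the sets of strings coding them are $\Sigma^0_\alpha(T\oplus Z)$ for all $T$. A real which is $\alpha$-generic$(Z)$ relative to $T$ lies in every $D^T_k$, so it is not in $A$. Thus $A$ is countable and (5) holds.

Finally, if (1) fails then Lemmas \ref{compare} and \ref{fubini} refute both (5) and (6).
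\end{proof}

\begin{corr}
The statement ``every Borel selector has co-countable range'' is not provable in ZC. For each recursive ordinal $\alpha$, it is not provable in ZFC$^-+{}$``$V_{\omega+\alpha}$ exists''.
\end{corr}

\begin{proof}
These theories contain $\mathrm Z_2+\mathrm{AC}$ and do not prove Borel determinacy \cite{Fr71,MarBook}.
\end{proof}

\section{Borel Equivalence Relations}

Fix a Borel equivalence relation $E$ on $2^\omega$. Let $\PT_E$ be the set of perfect trees whose paths are pairwise inequivalent. Silver's theorem \cite{Silver} says that $\PT_E$ is nonempty if $E$ has uncountably many classes. We prove the following extension of Theorem \ref{main}.

\begin{theorem}\label{silver}
Let $\B\subseteq\PT\times2^\omega$ be Borel, and suppose that $\B^T\cap[T]\neq\emptyset$ for every $T\in\PT_E$. Then every real outside countably many $E$-classes belongs to $\B^T\cap[T]$ for some $T\in\PT_E$.
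\end{theorem}

In the game of Section 2, nothing forces different outcomes of a strategy for I to be inequivalent. We therefore give II a second way to win, by listing countably many reals one of which is equivalent to the outcome. This creates two difficulties.

Player I must be able to specify a real without letting II copy its class. We handle this by coding the real at a high Borel level, in the spirit of Friedberg's jump inversion theorem.

Player II must be able to name a tree of inequivalent outcomes, but naming it may change the outcomes. We handle this by coding the tree into a part of her play which does not affect their classes.

Both codings use a uniform version of Mycielski's theorem \cite{Myc}.

\begin{lemma}\label{myc}
Let $g_w:2^\omega\to2^\omega$ be functions and $R^w\subseteq2^\omega\times2^\omega$ meager relations, both Borel jointly in a parameter $w$ from a standard Borel space. Suppose that $(u,u')\in R^w$ whenever $g_w(u)=g_w(u')$. Then there are perfect trees $S_w$ and $T_w$, Borel in $w$, such that no two distinct paths of $S_w$ are $R^w$-related and $g_w$ maps $[S_w]$ bijectively onto $[T_w]$.
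\end{lemma}

\begin{proof}
By (F3), choose decreasing dense open sets $D_k\subseteq 2^\omega\times2^\omega$ whose intersection misses $R^w$. Applying (F3) to each bit of $g_w$, choose decreasing dense open sets $O_k\subseteq2^\omega$ such that the restriction of $g_w$ to $O=\bigcap_kO_k$ is continuous. Say that a string $s$ decides a bit of $g_w$ if that bit is constant on $[s]\cap O$. This is the same as being constant on a comeager subset of $[s]$, so it is a Borel condition by (F2).

Build a scheme $z$ by always taking the first possible level $k\geq1$ such that, for all distinct $t,t'\in2^k$,
$$[z_t]\subseteq O_k,\qquad [z_t]\times[z_{t'}]\subseteq D_k,\qquad z_t\mbox{ decides the first $k$ bits of }g_w.$$
Such a level exists by density. Let $S_w=T_z$. Pairs of distinct paths of $S_w$ avoid $R^w$, so $g_w$ is continuous and injective on $[S_w]$. The image is a perfect set. Its tree $T_w$ can be read off from the decided bits, so it is Borel in $w$.
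\end{proof}

Write $E_g$ for the relation $\{(u,u')\mid g(u)\mathrel{E}g(u')\}$. If $E_{g_w}$ is meager, we may take it for $R^w$. The lemma then gives a tree $T_w\in\PT_E$ whose paths lie in the range of $g_w$.

From now on we identify $2^\omega$ with its finite and countable powers, and we regard perfect trees as reals. Fix a list $(F_p\mid p\in2^\omega)$ of the continuous maps from $2^\omega$ to itself such that $F_p(x)$ is Borel in $(p,x)$. The first coding is for player I.

\begin{lemma}\label{hideI}
There is a Borel function $\pi:2^\omega\to2^\omega$ with the following property. Let $\nu:2^\omega\to(2^\omega)^\omega$ be continuous. Then for every $X$ outside countably many $E$-classes, there is an $a$ such that $\pi(a)=X$ and no entry of $\nu(a)$ is equivalent to $X$.
\end{lemma}

\begin{proof}
View $a$ as a pair $(p,u)$, and view the values of $F_p$ as sequences of reals. Define equivalence relations by
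$$u\sim_{p,k}u'\iff F_p(p,u)_k\mathrel{E}F_p(p,u')_k.$$
Let $R^p$ consist of the diagonal and of the pairs which, for some $k$, lie in a common meager $\sim_{p,k}$-class. This is Borel jointly in $p$ by (F2). Its sections are meager, so it is meager by (F1). Apply Lemma \ref{myc} with $g_p$ the identity to get trees $S_p$. Put $\pi(p,u)=X$ if $u=h_{S_p}(X\oplus Y)$ for some $Y$, and $\pi(p,u)=0^\omega$ if $u\notin[S_p]$. This function is Borel.

Given $\nu$, choose $p$ with $F_p=\nu$. Each $\sim_{p,k}$ has only countably many nonmeager classes, and each of these is the preimage of one $E$-class. Let $X$ lie outside all the $E$-classes which arise in this way. For each $k$, the set of $u$ with $\nu(p,u)_k\mathrel{E}X$ is empty or is a meager $\sim_{p,k}$-class. So it contains at most one path of $S_p$. Uncountably many paths $u$ of $S_p$ satisfy $\pi(p,u)=X$, and hence one of them lies in none of these sets.
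\end{proof}

The second coding is for player II. We view her play $b$ as a triple $(q,n,v)$, where $n=(n_k\mid k\in\omega)$ is a sequence of reals.

\begin{lemma}\label{hideII}
There is a Borel function $b\mapsto T(b)\in\PT_E$, defined on a Borel set, with the following property. Let $\sigma:2^\omega\to2^\omega$ be continuous, and suppose that for all $b=(q,n,v)$ the real $\pi(\sigma(b))$ is equivalent to no $n_k$. Then there is a $T\in\PT_E$ such that every $X\in[T]$ equals $\pi(\sigma(b))$ for some $b$ with $T(b)=T$.
\end{lemma}

\begin{proof}
Let $g_{q,n}(v)=\pi(F_q(q,n,v))$. Call the pair $(q,n)$ \emph{diffuse} if $E_{g_{q,n}}$ is meager. This is a Borel condition by (F2). We define $T(q,n,v)$ by cases.

\medskip\noindent Case 1: $(q,n)$ is diffuse. Lemma \ref{myc} gives a tree $T_{q,n}\in\PT_E$ whose paths lie in the range of $g_{q,n}$. Put $T(q,n,v)=T_{q,n}$ for all $v$.

\medskip\noindent Case 2: $(q,n)$ is not diffuse. By (F1) some class of $E_{g_{q,n}}$ is nonmeager, so $E_{g_{q,n}}$ is comeager in $[s]\times[s]$ for some string $s$. Take the first such $s$ and let
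$$K_{q,n}=\{v\in[s]\mid g_{q,n}(v)\mathrel{E}g_{q,n}(v')\mbox{ for comeager many }v'\in[s]\}.$$
This set is comeager in $[s]$ and is Borel jointly in $(q,n)$. The function $g_{q,n}$ maps it into a single $E$-class, which we call $e(q,n)$.

We can choose a perfect tree $U_{q,n}$ with $[U_{q,n}]\subseteq K_{q,n}$ in a Borel way. To do so, apply Lemma \ref{myc} to the function $u\mapsto su$ and the relation ``$u=u'$ or $su\notin K_{q,n}$''. For each real $r$ define
$$G_{q,r}(n)=g_{q,n}(h_{U_{q,n}}(r)).$$
To make $G_{q,r}$ total, set $G_{q,r}(n)=0^\omega$ when $(q,n)$ is diffuse. If $(q,n)$ is not diffuse, then
\begin{equation}\label{blind}
G_{q,r}(n)\in e(q,n)\quad\mbox{for every }r.
\end{equation}

Consider the Borel set of pairs $(q,r)$ such that $r$ is a perfect tree and $E_{G_{q,r}\circ h_r}$ is meager. For these pairs, Lemma \ref{myc} gives a tree $T'_{q,r}\in\PT_E$ whose paths lie in the range of $G_{q,r}$. If $v=h_{U_{q,n}}(r)$ and $T'_{q,r}$ is defined, put $T(q,n,v)=T'_{q,r}$. Otherwise leave $T(q,n,v)$ undefined. Since $r$ is recovered from $(q,n,v)$ in a Borel way, this completes the definition of a Borel function.

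\medskip
Now let $\sigma$ be as in the statement, and choose $q$ with $F_q=\sigma$. If $(q,n)$ is diffuse for some $n$, then $T=T_{q,n}$ is as required. So assume that no $(q,n)$ is diffuse.

There are uncountably many classes $e(q,n)$. Otherwise let $n$ list a member of each of them. For $v\in K_{q,n}$, the real $\pi(\sigma(q,n,v))$ lies in $e(q,n)$ and so is equivalent to some $n_k$, contrary to hypothesis.

By (\ref{blind}), the equivalence relation $e(q,n)=e(q,n')$ is Borel. Silver's theorem gives a perfect tree $r$ whose paths $n$ have distinct classes $e(q,n)$. By (\ref{blind}) for this $r$, the relation $E_{G_{q,r}\circ h_r}$ is equality. Hence $T=T'_{q,r}$ is defined.

Let $X\in[T]$, say $X=G_{q,r}(n)$. For $b=(q,n,h_{U_{q,n}}(r))$ we have $\pi(\sigma(b))=X$ and $T(b)=T$, as desired.
\end{proof}

\begin{proof}[Proof of Theorem \ref{silver}]
Players I and II alternate bits to build reals $a$ and $b=(q,n,v)$ respectively. Let $X=\pi(a)$. Player II wins iff one of the following holds:
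\begin{itemize}
\item[(i)] $X\mathrel{E}n_k$ for some $k$;
\item[(ii)] $T(b)$ is defined and $X\in\B^{T(b)}\cap[T(b)]$.
\end{itemize}
The game is Borel, hence determined. A strategy for either player gives that player's real as a continuous function of the opponent's.

Suppose I has a winning strategy $\sigma$. Then (i) never holds in a play against $\sigma$, so Lemma \ref{hideII} gives a tree $T\in\PT_E$. Choose $X\in\B^T\cap[T]$, and then $b$ with $\pi(\sigma(b))=X$ and $T(b)=T$. By playing $b$, player II satisfies (ii), a contradiction.

Hence II has a winning strategy $\tau$. Let $\nu(a)$ be the middle coordinate of $\tau(a)$. By Lemma \ref{hideI}, for each $X$ outside countably many classes there is a play $a$ against $\tau$ with $\pi(a)=X$ for which (i) fails. Then (ii) holds, and $T(\tau(a))$ is the required tree.
\end{proof}

\begin{corr}
For all $\alpha$ and $Z$, every real outside countably many $E$-classes is $\alpha$-generic$(Z)$ relative to a perfect tree whose paths are pairwise inequivalent.
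\end{corr}

\begin{proof}
Let $\B^T$ be the set of reals which are $\alpha$-generic$(Z)$ relative to $T$.
\end{proof}

Theorem \ref{silver} is false for analytic $E$, since such a relation can have uncountably many classes while $\PT_E$ is empty. Silver's theorem holds for coanalytic relations as well, but for them the game above is no longer Borel. We do not know whether Theorem \ref{silver} extends to that case.

\end{document}
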